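# The defect of strong approximation and the homotopy type of homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a homogeneous space of a connected linear group over a number field, with arbitrary stabilizers. We give a necessary and sufficient condition for the Brauer–Manin obstruction to be the only obstruction to strong approximation on $X$ over all sufficiently large number fields. It involves only the homotopy type of $X(\mathbf C)$. As a consequence we determine the linear groups, connected or not, whose non-abelian Poitou–Tate sequence is exact over such fields. We also show that the Brauer–Manin obstruction is insufficient on every smooth variety with a rational point, first Betti number zero and non-abelian geometric fundamental group, and, over large fields, on every Enriques surface.

## 1. Introduction

Throughout, $k$ is a number field, $\bar k$ is its algebraic closure in $\mathbf C$, and $\Gamma_k=\operatorname{Gal}(\bar k/k)$. A *variety* is smooth, quasi-projective and geometrically integral, and $\bar X=X\times_k\bar k$. We write $X(\mathbf A_k)_\bullet$ for the space of adelic points with each archimedean factor replaced by its set of connected components. The subset orthogonal to $\operatorname{Br}X=H^2(X,\mathbf G_m)$ is denoted $X(\mathbf A_k)_\bullet^{\operatorname{Br}}$. We say that $X$ *satisfies* (SA) *over* $k$ if $X(k)$ is dense in this subset. A statement holds *for all large $K$* if there is a finite extension $k_0/k$ such that it holds for every finite extension $K/k_0$.

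The symbols $\pi_i(X)$ and $H_i(X)$ denote the homotopy and integral homology groups of $X(\mathbf C)$. If $\Delta$ is a subgroup of $\pi_1(X)$, the Hurewicz map factors through the coinvariants of $\Delta$, giving
$$h:\pi_2(X)_\Delta\longrightarrow H_2(X).$$
Consider the following condition, which makes sense for any connected CW complex.

> **(H)** The group $\pi_1(X)$ is abelian, and for every subgroup $\Delta\subset\pi_1(X)$ the map $h$ is injective on the torsion subgroup of $\pi_2(X)_\Delta$.

Our main result is the following.

**Theorem (Theorem 4.8).** *Let $X$ be a homogeneous space of a connected linear $k$-group, with arbitrary stabilizers. For all large $K$, the variety $X$ satisfies* (SA) *over $K$ if and only if $X(\mathbf C)$ satisfies* (H).

The closest earlier results are these.

- Property (SA) was proved by Harari [Har2] for tori, by Colliot-Thélène and Xu [CTX] for quotients of simply connected groups by connected or finite commutative subgroups, by Demarche [Dem1] for connected linear groups, and by Borovoi and Demarche [BD] for connected stabilizers. These results hold over any number field, under a non-compactness hypothesis.
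- Demarche [Dem2] showed that (SA) fails for $\mathrm{SL}_n/F$ when $F$ is a constant non-commutative finite nilpotent group and the field has enough roots of unity. Colliot-Thélène and Wittenberg [CTW] showed the Brauer–Manin obstruction to be insufficient for integral points on the complement of a certain conic.
- Demeio [Dmo] proved that the *étale* Brauer–Manin obstruction suffices for arbitrary stabilizers. The theorem says exactly when the étale covers can be dispensed with.

The part of (H) which concerns $\pi_1$ is a case of a statement valid for all varieties and all number fields.

**Theorem (Theorem 3.2).** *Let $\varphi:Z\to X$ be a morphism of $k$-varieties inducing zero on $H_1(-)\otimes\mathbf Q$, and let $z\in Z(k)$. Suppose that the image of $\pi_1^{\text{ét}}(\bar Z)$ in $\pi_1^{\text{ét}}(\bar X)$ meets the closed commutator subgroup non-trivially. Then, for any finite set of places $S$, every neighbourhood of $\varphi(z)$ in $X(\mathbf A_k)^{\operatorname{Br}}$ contains a point whose projection to $X(\mathbf A_k^S)$ is outside the closure of $X(k)$.*

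One may take $Z=X$ when $b_1(X)=0$, or a smooth connected fibre of the Albanese map in general. This is a version, with Brauer–Manin obstruction, of Minchev's theorem [Min] that strong approximation forces simple connectedness. The method of altering a rational point at a single place is due to Harari [Har1], who treated proper varieties under additional hypotheses. The new point is that nothing is assumed about the Brauer group. We also prove that (SA) fails for all large $K$ on every Enriques surface (Theorem 3.4). The first example of such a failure was given by Harari and Skorobogatov [HS].

**Remark 1.1.** When $\pi_1(X)$ is abelian, we do not obtain a criterion over each given number field, only over large ones. Nothing here concerns weak approximation on homogeneous spaces, which is tied to the inverse Galois problem. For the general relation between descent obstructions and homotopy types, see Harpaz and Schlank [HSc].

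Section 2 controls the whole Brauer group at almost all places. Section 3 applies this to arbitrary varieties, and Section 4 proves the main theorem. Section 5 treats the Poitou–Tate sequence of a disconnected group, with examples. Section 6 draws the consequences for integral points.

## 2. The Brauer group at places of good reduction

We show here that, along a curve which is trivial in $H_1$, all Brauer classes are constant at almost all places. The exceptional set does not depend on the class. For proper varieties with torsion-free geometric Picard group, results of this kind are due to Colliot-Thélène and Skorobogatov [CTS2] and to Bright and Newton [BN].

Varieties and morphisms are spread out over a dense open subset of $\operatorname{Spec}\mathcal O_k$, and the models are written in script letters.

**Lemma 2.1.** *Let $\varphi:Z\to X$ induce zero on $H_1$. For almost all primes $p$, the following holds for every finite extension $K/k$ and every place $v\mid p$ of $K$. If $A\in\operatorname{Br}X_{K_v}$ has order prime to $p$, then $\varphi^*A$ is constant on $\mathcal Z(\mathcal O_v)$.*

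*Proof.* After removing finitely many primes, $\mathcal X$ and $\mathcal Z$ have smooth compactifications whose boundaries are relative normal crossings divisors. Let $n$ be the order of $A$ and $\kappa$ the residue field of $v$. By purity, $A$ has a residue $r\in H^1(\mathcal X_\kappa,\mathbf Z/n)$. The value of $A$ at an integral point is determined by the value of $r$ at its reduction.

As $p\nmid n$, specialization identifies the map $H^1(\mathcal X_{\bar\kappa},\mathbf Z/n)\to H^1(\mathcal Z_{\bar\kappa},\mathbf Z/n)$ with its complex counterpart, which is zero. So $\varphi^*r$ comes from $H^1(\kappa,\mathbf Z/n)$. ∎

For the $p$-primary part, we first reduce to projective varieties. Let $X^c$ be a smooth projective compactification of $X$.

**Lemma 2.2.** *For almost all $p$, every $p$-primary element of $\operatorname{Br}X$ is the sum of a $p$-primary element of $\operatorname{Br}X^c$ and of the image of a class in*
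$$\operatorname{Ker}\big(H^2(X,\mu_{p^\infty})\to H^2(\bar X,\mu_{p^\infty})\big).$$

*Proof.* The quotient $\operatorname{Br}\bar X/\operatorname{Br}\bar X^c$ embeds in a finite sum of groups $H^1(\bar D_i,\mathbf Q/\mathbf Z)$, where the $D_i$ are smooth open subsets of the boundary divisors. The Galois invariants of this sum are finite, by Katz and Lang [KL]. Moreover $\operatorname{Br}X^c\to(\operatorname{Br}\bar X^c)^{\Gamma_k}$ has finite cokernel [CTS1]. So for large $p$ we may subtract an element of $\operatorname{Br}X^c$ and assume that our class $A$ dies in $\operatorname{Br}\bar X$.

Lift $A$ to $\alpha\in H^2(X,\mu_{p^\infty})$. Its geometric image $\bar\alpha$ is an invariant element of $\operatorname{Pic}\bar X\otimes\mathbf Q_p/\mathbf Z_p$. The group $\operatorname{Pic}\bar X$ is finitely generated modulo a divisible subgroup. Hence there is a finite Galois extension $L/k$, independent of $p$, such that $\bar\alpha$ comes from $\operatorname{Pic}X_L\otimes\mathbf Q_p/\mathbf Z_p$. If $p\nmid[L:k]$, taking norms shows that it comes from $\operatorname{Pic}X\otimes\mathbf Q_p/\mathbf Z_p$. Subtracting this class from $\alpha$ does not change $A$. ∎

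**Lemma 2.3.** *Let $V$ be a projective variety and $D\subset V$ a smooth, closed, geometrically integral curve such that $H_1(D)\to H_1(V)$ is zero. For almost all $p$ and all $v\mid p$, every $p$-primary class $A\in\operatorname{Br}V$ is constant on $D(k_v)$.*

*Proof.* Put $U=V\setminus D$ and let $J$ be the Jacobian of $D$. Take $p\geq5$, unramified in $k$ and prime to $\deg D$, such that $(V,D)$ has good reduction above $p$. Require also that $H^*(V(\mathbf C),\mathbf Z)$ and $H^*_c(U(\mathbf C),\mathbf Z)$ have no $p$-torsion. We work over $k_v$, and may assume $D(k_v)\neq\emptyset$.

Lift $A$ to $\alpha\in H^2(V,\mu_{p^n})$. After subtracting a multiple of the hyperplane class, $\bar\alpha$ restricts to zero on $\bar D$. The hypothesis on $H_1$ gives an exact sequence
$$0\to J[p^n]\to H^2_c(\bar U,\mu_{p^n})\to H^2(\bar V,\mu_{p^n})\to H^2(\bar D,\mu_{p^n}).$$
Pulling back along $1\mapsto\bar\alpha$, we obtain an extension of Galois modules
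$$0\to J[p^n]\to W\to\mathbf Z/p^n\to0,$$
with class $w\in H^1(k_v,J[p^n])$. Up to sign, $w$ is the image of $\alpha|_D$ in the Hochschild–Serre spectral sequence. This is the compatibility of that spectral sequence with the triangle $R\Gamma_c(\bar U)\to R\Gamma(\bar V)\to R\Gamma(\bar D)$; compare [Jan, §9]. Thus the image of $w$ in $H^1(k_v,J)=\operatorname{Br}D_{k_v}/\operatorname{Br}k_v$ is the class of $\pm A|_D$.

The module $W$ is a subquotient of the lattice $H^2_c(\bar U,\mathbf Z_p(1))\oplus\mathbf Z_p$. Now $U$ is the complement of a smooth divisor in the blow-up of $V$ along $D$, and this pair has good reduction. By Faltings [Fal], the lattice spans a crystalline representation, with Hodge–Tate weights in $\{-1,0,1\}$.

We use two facts from Fontaine–Laffaille theory [FL].

- For weights in an interval of length at most $p-2$, the functor from finite filtered modules to Galois modules is exact and fully faithful. Its image contains all finite subquotients of crystalline lattices with these weights.
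- The filtered modules with weights in $\{0,1\}$ correspond to finite flat commutative group schemes of $p$-power order over $\mathcal O_v$.

So $W$ comes from a filtered module. Its weights are those of $J[p^n]$ and of $\mathbf Z/p^n$, and hence lie in $\{0,1\}$. The extension therefore prolongs to an extension of finite flat group schemes, that is, $w$ comes from $H^1_{\mathrm{fppf}}(\mathcal O_v,\mathcal J[p^n])$. Since $H^1(\mathcal O_v,\mathcal J)=0$ by Lang's theorem, $w$ dies in $H^1(k_v,J)$. ∎

**Proposition 2.4.** *Let $C$ be a curve and $\varphi:C\to X$ a morphism inducing zero on $H_1$. For almost all places $v$, every $A\in\operatorname{Br}X$ is constant on $\varphi(\mathcal C(\mathcal O_v))$.*

*Proof.* Let $p$ be the residue characteristic. By Lemma 2.1 we need only treat the two kinds of classes in Lemma 2.2.

Suppose $\alpha\in H^2(X,\mu_{p^\infty})$ dies on $\bar X$. Its image in $H^1(k,H^1(\bar X,\mu_{p^\infty}))$ pulls back to zero on $C$. So $\varphi^*\alpha$ comes from $k$.

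For classes coming from $X^c$, let $D\subset\mathbf P^3$ be the smooth completion of $C$. Since $H_1(C)\to H_1(D)$ is onto, Lemma 2.3 applies to the graph $D\subset X^c\times\mathbf P^3$. ∎

## 3. Strong approximation and the fundamental group

The varieties in this section carry no group action. We begin with a standard lemma, which will be used three times.

**Lemma 3.1.** *Let $Y\to X$ be a torsor under a finite $k$-group $\Phi$. Suppose $x_n\in X(k)$ converges to $(x_v)$ in $X(\mathbf A_k^S)$, with $S$ finite. Along a subsequence, the class of $Y_{x_n}$ is a fixed element $\eta\in H^1(k,\Phi)$, and $\eta_v=[Y_{x_v}]$ for all $v\notin S$.*

*Proof.* The points $x_n$ are integral outside a fixed finite set of places. So the torsors $Y_{x_n}$ are unramified outside a fixed finite set, and Hermite's theorem leaves finitely many possibilities. Finally, the class of a fibre is locally constant on $X(k_v)$. ∎

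### 3.1. Non-abelian fundamental groups

**Theorem 3.2.** *Let $\varphi:Z\to X$ induce zero on $H_1(-)\otimes\mathbf Q$, let $z\in Z(k)$, and put $x=\varphi(z)$. Suppose that some $\gamma\in\pi_1^{\text{ét}}(\bar Z,z)$ maps to a non-trivial element of the closed commutator subgroup of $\pi=\pi_1^{\text{ét}}(\bar X,x)$. Let $S$ be a finite set of places. Then $x$ is a limit of points of $X(\mathbf A_k)^{\operatorname{Br}}$ whose projections to $X(\mathbf A_k^S)$ are outside the closure of $X(k)$.*

*Proof.* Let $\Phi$ be a quotient of $\pi$ by an open characteristic subgroup, in which $\gamma$ survives. The point $x$ makes $\Phi$ a finite $k$-group and provides a $\Phi$-torsor $Y\to X$ with a rational point above $x$.

The map $\pi_1^{\text{ét}}(\bar Z,z)\to\pi^{\mathrm{ab}}$ has finite image. Its kernel is Galois-stable and contains $\gamma$. Replacing $Z$ by the corresponding pointed cover, we may assume that $H_1(Z)\to H_1(X)$ is zero.

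The component $Z'$ of $Y\times_XZ$ through the marked point is geometrically connected. Its degree $d$ over $Z$ exceeds $1$, because of $\gamma$. By Bertini's theorem there is a smooth curve $C\subset Z$ through $z$ whose inverse image $C'\subset Z'$ is geometrically connected.

Let $L/k$ be a finite Galois extension splitting $\Phi$. Let $v\notin S$ be a place split in $L$, whose residue field $\kappa$ has large order $q$. Both $\mathcal C$ and $\mathcal C'$ have $q+O(\sqrt q)$ points over $\kappa$. As $d>1$, some point of $\mathcal C(\kappa)$ does not split completely in $\mathcal C'$. Lift it to $c_v\in\mathcal C(\mathcal O_v)$. Since $\Phi$ is constant over $k_v$, the torsor $Y_{\varphi(c_v)}$ is non-trivial.

Let $x^{(v)}$ be the adelic point equal to $\varphi(c_v)$ at $v$ and to $x$ elsewhere. It is orthogonal to $\operatorname{Br}X$ by Proposition 2.4, and it tends to $x$ as $q\to\infty$.

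Suppose its projection were a limit of rational points. Lemma 3.1 would give $\eta\in H^1(k,\Phi)$ which is non-trivial at $v$ and trivial at all places outside $S\cup\{v\}$. By Chebotarev's theorem, $\eta$ becomes trivial over $L$. As $v$ splits in $L$, this forces $\eta_v$ to be trivial, a contradiction. ∎

**Corollary 3.3.** *If $b_1(X)=0$ and $\pi_1^{\text{ét}}(\bar X)$ is not abelian, then $X(k)$ is nowhere dense in $X(\mathbf A_k)_\bullet^{\operatorname{Br}}$.*

*Proof.* Apply the theorem with $Z=X$ at each rational point. ∎

### 3.2. A variant: surfaces with $p_g=q=0$

Commutativity of the fundamental group does not ensure (SA). We illustrate this using the main theorem of the preprint [ANP], which is not needed elsewhere in the paper. It reads as follows.

> Let $Y$ be smooth and proper over a $p$-adic field, with $H^0(Y,\Omega^2)\ne0$. Suppose $Y$ has good reduction and the special fibre has the same Hodge numbers as $Y$. Then there are a finite extension $L$ and a class $A\in\operatorname{Br}(Y_L)[p]$ whose evaluation map $Y(L')\to\operatorname{Br}(L')[p]$ is onto for every finite extension $L'/L$.

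**Theorem 3.4.** *Let $X$ be a projective surface with $p_g=q=0$ and $\pi_1^{\text{ét}}(\bar X)\neq1$, for instance an Enriques surface. Then* (SA) *fails for $X$ over all large $K$.*

*Proof.* The group $H_1(X)$ is finite. After enlarging $k$, choose a geometrically connected Galois étale cover $Y\to X$, with constant group $\Phi\ne1$, which induces zero on $H_1$. Since $\chi(\mathcal O_Y)=|\Phi|\geq2$, we have $p_g(Y)>0$.

The group $\operatorname{Br}\bar X$ is finite and $\operatorname{Pic}\bar X$ is finitely generated. So a single integer $c>0$ kills $\operatorname{Br}X_K/\operatorname{Br}K$ for all $K$. Fix a prime $p\nmid c$ large enough for Lemma 2.1 to apply to $Y\to X$, and for the theorem of [ANP] to apply to $Y$.

The group $H^2(\bar Y,\mu_p)$ is unchanged by extension of the algebraically closed base field. So we can find a number field $k_0$, a place above $p$, and a class $A\in\operatorname{Br}(Y_{k_0})[p]$ whose evaluation is onto over every finite extension of that completion. Enlarge $k_0$ so that there is a point $y_0\in Y(k_0)$ with $A(y_0f)=0$ for all $f\in\Phi$.

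Let $K\supset k_0$, let $v$ lie above the chosen place, and take $y_v\in Y(K_v)$ with $A(y_v)\neq0$. Put $y_w=y_0$ for $w\neq v$. By Lemma 2.1, the image $x$ of $(y_w)$ is orthogonal to $\operatorname{Br}X_K$.

Suppose $x$ is a limit of points of $X(K)$. By Lemma 3.1 and Chebotarev's theorem, a subsequence lifts to $Y(K)$. A further subsequence converges at the finite places to $(y_wf_w)$, for some $f_w\in\Phi$. Translating by $f_v^{-1}$, we may assume $f_v=1$. The reciprocity law for $A$ then gives $A(y_v)=0$, a contradiction. ∎

## 4. Strong approximation in homogeneous spaces

In this section $X$ is a homogeneous space of a connected linear group $G$. We compare $X$ with the simply connected fibres of its finite covers.

### 4.1. A normal form

Enlarge $k$ so that $X=G/H$ and $G$ is split. By Levi's theorem we may replace $G$ by a cover $G_1\rtimes R$, where $R$ is a torus and $G_1$ is an extension of a simply connected semisimple group by a unipotent group.

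The quotient $T=G/G_1H$ is a torus. The fibres of the natural map $a:X\to T$ are the orbits of $G_1$. Choose a homomorphism $T\to R$ whose composite with $R\to T$ is $t\mapsto t^N$, for some $N\ge1$. Then $G_1\rtimes T$ is still transitive on $X$. So we may assume
$$G=G_1\rtimes T,\qquad a(tx)=t^Na(x)\quad(t\in T).$$
The image of $H$ in the quotient $G/G_1=T$ is now $T[N]$. In particular $H^0\subset G_1$.

Put $E=H/H^0$ and $\tilde X=G/H^0$. Then $\tilde X\to X$ is a right $E$-torsor. There are a surjection $\zeta:E\to T[N]$ and a map $b:\tilde X\to T$ satisfying
$$b(t\tilde xe)=t\,b(\tilde x)\,\zeta(e).$$
The fibre $Y=b^{-1}(1)=G_1/H^0$ is simply connected, and $\tilde X\cong T\times Y$. Since $G_1(\mathbf C)$ is $2$-connected,
$$M:=\pi_2(X)=\pi_2(Y)=H_2(Y)=\pi_1(H^0).$$
The subgroup $\pi_1(\tilde X)=\pi_1(T)$ acts trivially on $M$. So $\pi_1(X)$ acts through its quotient $E$, by deck transformations on $M\subset H_2(\tilde X)$. In condition (H) we may therefore let $\Delta$ range over the subgroups of $E$.

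**Proposition 4.1.** *If $\pi_1(X)$ is not abelian, then $X(K)$ is nowhere dense in $X(\mathbf A_K)_\bullet^{\operatorname{Br}}$. This holds for every number field $K$ over which the homogeneous space is defined.*

*Proof.* Let $x\in X(K)$, and let $Z$ be its orbit under the kernel of the maximal toric quotient of the original group. Geometrically $Z$ is a fibre of $a$. So $\pi_1(Z)$ is finite, and its image in $\pi_1(X)$ contains the commutator subgroup. The group $\pi_1(X)$ is finitely generated and virtually abelian, so it embeds in its profinite completion. Theorem 3.2 now applies at $x$. ∎

Together with [CTX, Theorem 4.5], this shows that over any number field, $\mathrm{SL}_n/\Phi$ with $\Phi$ finite satisfies (SA) if and only if $\Phi$ is commutative.

Until Theorem 4.8, **we assume that $\pi_1(X)$ is abelian.** We enlarge $k$ so that it is totally imaginary and contains $\mu_{N|E|}$, the group $E$ is constant, and $H^0$ is split. For $K\supset k$ we then have $X(\mathbf A_K)_\bullet=X(\mathbf A_K^f)$, the space of finite adelic points.

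### 4.2. The Brauer groups of the simply connected fibres

Let $K/k$ be finite and $\xi\in\operatorname{Hom}(\Gamma_K,E)$. Twisting gives an $E$-torsor $\tilde X^\xi\to X$, on which $G$ acts, and a map $b:\tilde X^\xi\to T^\xi$ to a $T$-torsor. By Hilbert's Theorem 90, $T^\xi$ has rational points. For $s\in T^\xi(K)$, the fibre $Y_s$ is a homogeneous space of $G_1$, geometrically isomorphic to $Y$.

Identify $\mu_\infty(\bar k)$ with $\mathbf Q/\mathbf Z$ by the exponential. Then
$$H^2(\bar X,\mu_\infty)=\operatorname{Hom}(H_2(X),\mathbf Q/\mathbf Z),\qquad H^2(\bar Y_s,\mu_\infty)=\operatorname{Hom}(M,\mathbf Q/\mathbf Z).$$

The group $\Gamma_K$ acts on the second of these through $\xi$. Indeed, transgression identifies $H^2(\bar Y,\mu_n)$ with $H^1(\bar H^0,\mu_n)$. This group embeds in $\hat T_H/n$, where $T_H$ is a split maximal torus of $H^0$, so the untwisted action is trivial. Moreover, restriction from $\tilde X$ to any geometric fibre of $b$ gives one and the same $E$-equivariant surjection onto $\operatorname{Hom}(M,\mathbf Q/\mathbf Z)$.

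**Lemma 4.2.** *Let $L$ be $K$ or a non-archimedean completion of $K$, and put $\Delta=\xi(\Gamma_L)$. There is an isomorphism, functorial in $L$,*
$$\operatorname{Br}(Y_{s,L})/\operatorname{im}\operatorname{Br}L\;\cong\;\operatorname{Hom}\big((M_\Delta)_{\mathrm{tors}},\mathbf Q/\mathbf Z\big).$$
*If $A\in\operatorname{Br}X_K$ is the image of $\alpha\in H^2(X_K,\mu_\infty)$, then its pull-back to $Y_s$ corresponds to $\bar\alpha\circ h$.*

*Proof.* We have $H^1(\bar Y_s,\mu_\infty)=0$ and $\operatorname{cd}L=2$. So the Hochschild–Serre spectral sequence identifies $H^2(Y_{s,L},\mu_\infty)/\operatorname{im}\operatorname{Br}L$ with $\operatorname{Hom}(M_\Delta,\mathbf Q/\mathbf Z)$.

To obtain the Brauer group we divide by the image of $\operatorname{Pic}(Y_{s,L})\otimes\mathbf Q/\mathbf Z$. Now $\operatorname{Pic}\bar Y_s=\operatorname{Hom}(\bar H^0,\mathbf G_m)=\operatorname{Hom}(M,\mathbf Z)$. The image of $\operatorname{Pic}Y_{s,L}$ has finite index in the invariants $\operatorname{Hom}(M_\Delta,\mathbf Z)$. We are therefore dividing by $\operatorname{Hom}(M_\Delta,\mathbf Z)\otimes\mathbf Q/\mathbf Z$, which is the group of characters of $M_\Delta$ that are trivial on torsion.

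The last assertion holds because $H_2(Y_s)\to H_2(X)$ is the Hurewicz map. ∎

We need three known facts about $Y_s$.

**Lemma 4.3.**

1. *$Y_s(K)$ is dense in $Y_s(\mathbf A_K^f)^{\operatorname{Br}}$.*
2. *Each class in $\operatorname{Br}Y_s$ is constant on the $G_1(K)$-orbits in $Y_s(K)$.*
3. *Let $v$ be a finite place and $y_0\in Y_s(K_v)$. Every character of $\operatorname{Br}(Y_{s,K_v})/\operatorname{Br}K_v$ has the form $A\mapsto\operatorname{inv}_v(A(y)-A(y_0))$ for some $y\in Y_s(K_v)$.*

*Proof.* The stabilizers are connected and $K$ is totally imaginary. So (1) follows from the Hasse principle of [Bor] and from [BD, Theorem 1.4]. Assertion (2) holds because $\operatorname{Br}G_{1,K}=\operatorname{Br}K$.

For (3), let $H'$ be the stabilizer of $y_0$. The map $Y_s(K_v)\to H^1(K_v,H')$ is onto, since $H^1(K_v,G_1)$ is trivial. There is an isomorphism $\operatorname{Pic}H'\cong\operatorname{Br}(Y_{s,K_v})/\operatorname{Br}K_v$. Under it, evaluation becomes Kottwitz's bijection $H^1(K_v,H')\to\operatorname{Hom}(\operatorname{Pic}H',\mathbf Q/\mathbf Z)$. See [Kot], [CTX, §§2–3] and [BD, §2]. ∎

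The torus will be handled by the next lemma, in which the bar denotes closure in $T(\mathbf A_K^f)$.

**Lemma 4.4.**

1. *If $u\in T(\mathbf A_K^f)$ and $u^N\in\overline{T(K)}$, then $u\in\overline{T(K)}\cdot\prod_vT[N]$.*
2. *The intersection $\overline{T(K)}\cap\prod_vT[N]$ is the diagonal copy of $T[N]$.*

*Proof.* We may assume $T=\mathbf G_m$. Then $\overline{K^*}=K^*\cdot\overline{\mathcal O_K^*}$, and $\overline{\mathcal O_K^*}\cong\mathcal O_K^*\otimes\hat{\mathbf Z}$ by Chevalley's theorem [Che]. An element of $\overline{K^*}$ which is a unit at every place lies in $\overline{\mathcal O_K^*}$. The torsion of this group is $\mu(K)$, which gives (2).

It also follows that $\overline{K^*}=K^*\cdot(\overline{K^*})^N$. Write $u^N=cz^N$ with $c\in K^*$ and $z\in\overline{K^*}$. Then $c$ is an $N$-th power at all finite places. As $\mu_N\subset K$, it is an $N$-th power in $K$. This gives (1). ∎

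### 4.3. Sufficiency of (H)

**Proposition 4.5.** *If* (H) *holds, then $X$ satisfies* (SA) *over all large $K$.*

*Proof.* Let $n$ be the exponent of $H_2(X)_{\mathrm{tors}}$. This torsion group embeds in $H_2(X)/n$, so each of its characters is induced by an element of the finite group $H^2(\bar X,\mu_n)$. Choose $k_0$ such that all these elements come from $H^2(X_{k_0},\mu_n)$, and let $K\supset k_0$. By (H) and Lemma 4.2, the map
$$\operatorname{Br}X_K\longrightarrow\operatorname{Br}Y_s/\operatorname{im}\operatorname{Br}K\tag{$*$}$$
is onto for all $\xi$ and $s$.

Let $x\in X(\mathbf A_K^f)^{\operatorname{Br}}$. It is orthogonal to the cup products of $[\tilde X]\in H^1(X_K,E)$ with $H^1(K,\hat E)$. By the Poitou–Tate sequence for $E$, the classes $[\tilde X_{x_v}]$ come from a global class $\xi$. So $x$ lifts to $\tilde x\in\tilde X^\xi(\mathbf A_K^f)$.

Choose $s\in T^\xi(K)$ and write $b(\tilde x)=us$ with $u\in T(\mathbf A_K^f)$. Then $a(x)\in u^NT(K)$. Since $a(x)$ is orthogonal to $\operatorname{Br}T_K$, class field theory gives $a(x)\in\overline{T(K)}$. By Lemma 4.4(1) and the surjectivity of $\zeta$, we may replace each $\tilde x_v$ by some $\tilde x_ve_v$ and so arrange that $u\in\overline{T(K)}$.

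The Brauer–Manin set and the closure of $X(K)$ are closed and stable under $G(K)$. Both are therefore stable under $\overline{T(K)}$. The point $u^{-1}\tilde x$ belongs to $Y_s(\mathbf A_K^f)$, and its image $u^{-1}x$ is orthogonal to $\operatorname{Br}X_K$. By $(*)$, the point $u^{-1}\tilde x$ is orthogonal to $\operatorname{Br}Y_s$. By Lemma 4.3(1) it is a limit of rational points. Hence so is $u^{-1}x$, and so is $x$. ∎

### 4.4. Necessity of (H)

A point of $X(K_v)$ has several lifts to $\tilde X^\xi$, and their Brauer invariants may differ. So an obstruction for one adelic lift might disappear for another. We avoid this by starting from a rational point whose lifts lie in a single orbit, and by creating the obstruction at one wildly ramified place.

**Lemma 4.6.** *Let $\Delta\subset E$ be a subgroup and $p$ a prime. For all large $K$ there are $\xi\in\operatorname{Hom}(\Gamma_K,E)$, a finite place $v$ and a point $y_0\in\tilde X^\xi(K)$ such that:*

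1. *$\xi(\Gamma_K)=\Delta$, and $\xi(\Gamma_{K_v})$ has index prime to $p$ in $\Delta$;*
2. *$y_0e\in G(K)\,y_0$ for every $e\in E$.*

*Proof.* Write $\Delta=\prod_{i=1}^r\mu_{n_i}$, and choose odd primes $\ell_1<\dots<\ell_r$ different from $p$. Let $\eta$ be the $\Delta$-torsor over $k(t)$ given by
$$z_i^{n_i}=1+t^{\ell_i}\qquad(1\le i\le r).$$
Each of these polynomials has a simple root which is not a root of the others. So $\eta$ is geometrically connected.

The twist $\tilde X^\eta$ is a homogeneous space of $G$ with connected stabilizers. The field $\bar k(t)$ has cohomological dimension $1$. By the theorems of Springer and Steinberg [Ser, III, §2], the set $\tilde X^\eta(\bar k(t))$ is non-empty and is a single orbit of $G(\bar k(t))$. So there are a point $y(t)$ and elements $g_e(t)$ with $y(t)e=g_e(t)y(t)$.

Choose $k_0$ such that these are defined over $k_0(t)$, and such that some place above $p$ has absolute ramification index at least $\ell_r$. Let $K\supset k_0$ and let $v$ lie above that place, with absolute ramification index $\epsilon\ge\ell_r$. By Hilbert's irreducibility theorem with approximation [Eke], there is $t_0\in K$ such that:

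- $t_0$ is a uniformizer at $v$;
- $\eta$, $y$ and the $g_e$ specialize at $t_0$;
- $\xi=\eta(t_0)$ has image $\Delta$.

Then $y_0=y(t_0)$ satisfies (2).

If a principal unit $w\neq1$ of $K_v$ is a $p$-th power, the binomial formula shows that $v(w-1)$ is divisible by $p$ or exceeds $\epsilon$. Now let $w=\prod(1+t_0^{\ell_i})^{a_i}$, with $0\le a_i<p$ not all zero. Then $v(w-1)$ is one of the $\ell_i$, so $w$ is not a $p$-th power. By Kummer theory $\xi(\Gamma_{K_v})$ surjects onto $\Delta/p\Delta$. This proves (1). ∎

**Proposition 4.7.** *If $\pi_1(X)$ is abelian and* (H) *fails, then* (SA) *fails over all large $K$.*

*Proof.* There are a subgroup $\Delta\subset E$ and an element $m\in M_\Delta$ of prime order $p$ with $h(m)=0$. Take $K,\xi,v,y_0$ as in Lemma 4.6. Put $s=b(y_0)$ and $\Delta_v=\xi(\Gamma_{K_v})$.

The composite of the transfer $M_\Delta\to M_{\Delta_v}$ with the projection is multiplication by $[\Delta:\Delta_v]$, which is prime to $p$. So $m$ is the image of a torsion element of $M_{\Delta_v}$. By Lemmas 4.2 and 4.3(3), there is $y_v\in Y_s(K_v)$ such that
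$$\operatorname{inv}_v\big(A(y_v)-A(y_0)\big)=\chi_A(m)\qquad\text{for all }A\in\operatorname{Br}Y_s.\tag{$**$}$$
Here $\chi_A$ is the character of $(M_\Delta)_{\mathrm{tors}}$ attached to $A$.

Put $y_w=y_0$ for $w\ne v$, and let $x\in X(\mathbf A_K^f)$ be the image of $(y_w)$. Since $h(m)=0$, Lemma 4.2 and $(**)$ show that $x$ is orthogonal to $\operatorname{Br}X_K$.

Suppose that $x$ is the limit of points $x_j\in X(K)$. By Lemma 3.1 and Chebotarev's theorem, we may assume that each $\tilde X_{x_j}$ has class $\xi$. Then $x_j$ lifts to $\tilde x_j\in\tilde X^\xi(K)$. As $\tilde X^\xi\to X$ is finite, the map on adelic points is proper. So along a subsequence,
$$\tilde x_j\longrightarrow(y_we_w)_w\qquad\text{for some }e_w\in E.$$
Replacing $\tilde x_j$ by $\tilde x_je_v^{-1}$, we may assume $e_v=1$.

Write $b(\tilde x_j)=z_js$ with $z_j\in T(K)$. Then $z_j$ tends to $(\zeta(e_w))_w$. By Lemma 4.4(2), $\zeta(e_w)$ is independent of $w$, and so equals $1$. Hence the points $z_j^{-1}\tilde x_j\in Y_s(K)$ also converge to $(y_we_w)_w$. This adelic point is therefore orthogonal to $\operatorname{Br}Y_s$.

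For $w\neq v$ we have $y_0e_w=gy_0$ with $g\in G(K)$. Applying $b$ shows that $g\in G_1(K)$. By Lemma 4.3(2), $A(y_0e_w)=A(y_0)$ for all $A\in\operatorname{Br}Y_s$. The reciprocity law and $(**)$ now give $\chi_A(m)=0$ for all $A$. By Lemma 4.2 this means $m=0$, a contradiction. ∎

**Theorem 4.8.** *Let $X$ be a homogeneous space of a connected linear $k$-group. There is a finite extension $k_0/k$ such that, for every finite extension $K/k_0$, the set $X(K)$ is dense in $X(\mathbf A_K)_\bullet^{\operatorname{Br}}$ if and only if $X(\mathbf C)$ satisfies* (H).

*Proof.* If $\pi_1(X)$ is not abelian, take $k_0$ with $X(k_0)\ne\emptyset$ and apply Proposition 4.1. Otherwise apply Propositions 4.5 and 4.7. ∎

## 5. The Poitou–Tate sequence for disconnected groups

We now translate Theorem 4.8 into Galois cohomology. Let $H$ be any linear algebraic $k$-group. Choose an embedding $H\subset\mathrm{SL}_n$ and put $X=\mathrm{SL}_n/H$.

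For $K$ totally imaginary, let $P^1(K,H)$ be the restricted product, over the finite places, of the finite sets $H^1(K_v,H)$ with respect to the sets $H^1(\mathcal O_v,\mathcal H)$. Let $B(H_K)$ be the group of classes in $\operatorname{Br}X_K$ which vanish at the base point. The Brauer–Manin pairing gives a complex of pointed sets
$$H^1(K,H)\longrightarrow P^1(K,H)\xrightarrow{\ \theta\ }\operatorname{Hom}(B(H_K),\mathbf Q/\mathbf Z).\tag{PT}$$
For connected $H$ one has $B(H_K)=\operatorname{Pic}H_K$, and (PT) is the exact sequence of Kottwitz [Kot]. It is the middle row of the sequence in [Dem1, §5].

**Theorem 5.1.** *For all large $K$, the sequence* (PT) *is exact if and only if the classifying space $BH(\mathbf C)$ satisfies* (H).

*Proof.* The map $X(\mathbf C)\to BH(\mathbf C)$ has $2$-connected fibre $\mathrm{SL}_n(\mathbf C)$. It induces isomorphisms on $\pi_1$, $\pi_2$ and $H_2$, so (H) holds for both spaces or for neither. It remains to show that exactness is equivalent to (SA).

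For almost all $v$, Lang's theorem shows that $H^1(\mathcal O_v,\mathcal H)$ injects into $H^1(K_v,H/H^0)$, and hence into $H^1(K_v,H)$. Torsors under $\mathrm{SL}_n$ are trivial over fields and over $\mathcal O_v$. It follows that $X(\mathbf A_K^f)\to P^1(K,H)$ is a continuous open surjection whose fibres are the orbits of $\mathrm{SL}_n(\mathbf A_K^f)$. By strong approximation for $\mathrm{SL}_n$, property (SA) holds exactly when the image of $H^1(K,H)$ is dense in $\operatorname{Ker}\theta$.

This image is closed. Indeed, take a large finite set $\Sigma$ and consider global classes that are integral outside $\Sigma$. The localizations of such a class outside $\Sigma$ are determined by its image in $H^1(K,H/H^0)$. By Hermite's theorem this image has finitely many possible values. So each of the open sets $\prod_{v\in\Sigma}H^1(K_v,H)\times\prod_{v\notin\Sigma}H^1(\mathcal O_v,\mathcal H)$ contains only finitely many points of the image. ∎

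**Examples.** Suppose first that $H=H^0\rtimes F$, and put $M=\pi_1(H^0)$. In the exact sequence
$$H_3(BH)\to H_3(F)\to M_F\to H_2(BH)$$
the first map is onto, so the last is injective. Condition (H) then says that $F$ is abelian and that $(M_\Delta)_{\mathrm{tors}}\to M_F$ is injective for all $\Delta\subset F$.

- The condition holds if $F$ is abelian and acts trivially on $M$. It also holds if $F$ has prime order and $M$ is torsion-free. These two cases cover the orthogonal groups $\mathrm O_n$.
- It fails for $\operatorname{Aut}(\mathrm{SL}_n)=\mathrm{PGL}_n\rtimes\mathbf Z/2$ when $n\geq3$. Here $F$ acts by $-1$ on $M=\mathbf Z/n$, and one takes $\Delta=1$.
- It fails for $\mathbf G_m^2\rtimes\mathbf Z/4$ with $M=\mathbf Z[i]$. For $\Delta=\{\pm1\}$ we have $M_\Delta=(\mathbf Z/2)^2$, whereas $M_F=\mathbf Z/2$.

Now let $H$ be the normalizer of a maximal torus in $\mathrm{SL}_2$, which is not a semidirect product of this form. Then $\mathrm{SL}_2/H$, the complement of a conic in $\mathbf P^2$, has the homotopy type of $\mathbf{RP}^2$. Here $M_F=\mathbf Z/2$ and $H_2=0$, so (H) fails. Yet $H$ and $\mathrm O_2$ have the same identity component, the same component group and the same action. Exactness of (PT) thus depends on the extension class as well.

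## 6. Integral points on homogeneous spaces

We finish with the integral Hasse principle. A *model* of $X_K$ is a flat $\mathcal O_K$-scheme of finite type with generic fibre $X_K$.

**Theorem 6.1.** *Let $X$ be a homogeneous space of a connected linear $k$-group. For all large $K$, the following are equivalent:*

1. *$X(\mathbf C)$ satisfies* (H);
2. *every model $\mathcal X$ of $X_K$ such that $\prod_v\mathcal X(\mathcal O_v)$ contains a point orthogonal to $\operatorname{Br}X_K$ has an $\mathcal O_K$-point.*

*Proof.* Take $K$ totally imaginary and as in Theorem 4.8. It suffices to show that the images of the sets $\prod_v\mathcal X(\mathcal O_v)$, which are open, form a basis of the topology of $X(\mathbf A_K^f)$.

Let $\prod_{v\in\Sigma}W_v\times\prod_{v\notin\Sigma}\mathcal X_0(\mathcal O_v)$ be a neighbourhood of $x$, where $\mathcal X_0$ is a model over $\mathcal O_{K,\Sigma}$. For each $v\in\Sigma$, choose an affine open subset $U\subset X_K$ containing $x_v$, with coordinates $f_i$. Choose $a_i\in K$ and $c\in K^*$ such that
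$$x_v\in\{y\in U(K_v):|f_i(y)-a_i|_v\le|c|_v\text{ for all }i\}\subset W_v.$$
The functions $(f_i-a_i)/c$ define a flat affine model of $U$ over a Zariski neighbourhood of $v$ in $\operatorname{Spec}\mathcal O_K$. Shrink this neighbourhood so that it avoids the other places of $\Sigma$, and so that away from $v$ the model is an open subscheme of $\mathcal X_0$. Gluing these models to $\mathcal X_0$ gives a model whose integral adelic points include $x$ and lie in the given neighbourhood. ∎
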